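\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{\mathcal{C}}
\newcommand{\Ds}{\mathcal{D}}
\newcommand{\As}{\mathcal{A}}
\newcommand{\ST}{\mathrm{ST}}
\newcommand{\DD}{\mathrm{DD}}
\newcommand{\dd}{\mathrm{dd}}
\newcommand{\tower}{\textsf{Tower}}
\newcommand{\hz}{\mathtt{0}}
\newcommand{\ho}{\mathtt{1}}
\newcommand{\vin}{\mathit{in}}
\newcommand{\vout}{\mathit{out}}
\newcommand{\kin}{\mathit{kin}}
\newcommand{\kout}{\mathit{kout}}

\title{Levels in concatenation hierarchies\\ cannot be approximated in elementary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

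\begin{document}
\maketitle

\begin{abstract}
We study the cost of locating regular languages, even roughly, in a concatenation hierarchy. First, we prove that for every $m\ge4$, it is \tower-hard to tell pairs of languages that are separable at level 4 of the Straubing-Th\'erien hierarchy from pairs that are not separable at level $m$. Then, we obtain the same kind of gap for membership, starting from level 11/2. Hence, no algorithm running in elementary time approximates the dot-depth of a star-free language within any function of its true value. Moreover, every class decidable in elementary time that contains level 11/2 contains star-free languages of arbitrarily large dot-depth. Finally, we extend both gaps, over a two-letter alphabet, to all hierarchies whose basis is finite or consists of group languages.
\end{abstract}

\section{Introduction}

Sch\"utzenberger's theorem~\cite{sch} yields an algorithm deciding whether a regular language is star-free. Cohen and Brzozowski~\cite{cb} refined the question by assigning to each star-free language its \emph{dot-depth}, which counts the alternations between concatenation and Boolean operations needed to define it. This number is unbounded~\cite{bk}, and it also measures quantifier alternation in first-order logic~\cite{thomas}. The dot-depth hierarchy and the closely related Straubing-Th\'erien hierarchy are the two main examples of \emph{concatenation hierarchies}. Determining the level of a given language in them has been a central problem of automata theory for five decades.

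Much of the progress came from \emph{separation}, which asks whether some language of a given level contains a first input language and avoids a second one. In both hierarchies, separation was shown decidable up to level 5/2~\cite{pzhigher,pzdd2,place}, and membership up to level 7/2~\cite{place,pzbpol}. A very recent preprint~\cite{every} announces that every level is decidable. This makes the cost of these problems the next question.

Its study was started by Place and Zeitoun~\cite{pzcomp}. They proved that in the Straubing-Th\'erien hierarchy, separation is \textsf{PSpace}-complete at level 3/2, and is \textsf{PSpace}-hard and in \textsf{ExpTime} at level 2. They also gave polynomial time algorithms for levels 1/2 and 1 of finitely based hierarchies over a fixed alphabet, and asked what happens higher up. Membership is \textsf{PSpace}-hard at every level for nondeterministic automata~\cite{arrighi}. We know of no published lower bound beyond \textsf{PSpace} for any level. At the top of the hierarchy the problems are tractable by the standards of this area: for the class of \emph{all} star-free languages, membership is \textsf{PSpace}-complete~\cite{chohuynh} and separation is in \textsf{ExpTime}~\cite{pzfo,pzcomp}.

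One may therefore hope that, whatever exact answers cost, a rough answer is affordable. For instance, one could look for an efficient test that accepts all languages of level $n$ and only languages of level at most $2n$. Decidable over-approximations of levels have indeed been sought for a long time (see~\cite{ak} for level two). We show that this hope fails, however large the tolerated error. Our contributions are as follows.
\begin{itemize}
\item For \textbf{every} $m\ge 4$, it is \tower-hard to distinguish pairs that are separable at level 4 of the Straubing-Th\'erien hierarchy from pairs that are not separable at level $m$ (Theorem~\ref{thm:sep}). Thus separation is non-elementary for every class between these two levels, with no assumption on the class.
\item For \textbf{every} $m\ge6$, it is \tower-hard to distinguish languages of level 11/2 from star-free languages outside level $m$ (Theorem~\ref{thm:mem}). Hence dot-depth has no elementary approximation algorithm, whatever the guarantee as a function of the true value.
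\item We derive that no finite set of $\omega$-identities valid at level 6 bounds the dot-depth, and that languages of level 11/2 may need sentences of non-elementary length even when any fixed number of alternations is allowed. We also transfer both gaps to all hierarchies with a finite basis or a basis of group languages, over two letters.
\end{itemize}

The results exclude in particular the elementary bounds for each $\Sigma_i$ stated in the withdrawn preprint~\cite{bcps}. A related phenomenon was found by Krebs, Lodaya, Pandya and Straubing~\cite{klps}: two-variable logic with a ``between'' relation defines languages of unbounded alternation depth. We show that this happens for \emph{every} large enough class with an elementary membership test.

Our proof uses three known ideas: the nested counters of Stockmeyer~\cite{stock}, the game arguments behind the strictness of the hierarchy~\cite{thomas84,pzhigher}, and the hiding of a run inside indistinguishable factors, as in the taggings of~\cite{pzcomp}. The new ingredient is a way to iterate the reduction inside itself. Each iteration raises the level of the positive instances by one and leaves the negative instances at level 4.

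\medskip\noindent
\textbf{Organization.} Section~\ref{sec:prelims} fixes the terminology. Section~\ref{sec:sep} derives the gap for separation from two operations on ``gadgets'', and Section~\ref{sec:rev} constructs the harder of the two. Section~\ref{sec:mem} treats membership and the applications. Three proofs are given in the appendices.

\section{Preliminaries}\label{sec:prelims}

\subsection{Regular languages and complexity}

A function is \emph{elementary} if it is bounded by a tower of exponentials of fixed height. Input languages are given by nondeterministic finite automata (NFAs). Since deterministic automata and syntactic monoids are computable from NFAs in elementary time, all our results hold for these representations as well. The alphabet is part of the input, except in Corollary~\ref{cor:bases}.

Let $N_0=1$ and $N_{s+1}=2^{N_s}$. We reduce from the following problem. Given a Turing machine $M$ and an integer $h\ge1$ in unary, does $M$ accept the empty input within $N_h$ tape cells? We simply say that $(M,h)$ \emph{accepts} or \emph{rejects}. This problem is complete for the class \tower{} under elementary reductions, and it has no elementary algorithm~\cite{schmitz}.

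\subsection{Concatenation hierarchies and gap problems}

A \emph{basis} $\Cs$ provides, for each alphabet, a Boolean algebra of regular languages that is closed under quotients. Its hierarchy starts with $\Cs[0]=\Cs$. For $n\in\mathbb N$, the level $\Cs[n+1/2]$ consists of the finite unions of products $L_0a_1L_1\cdots a_rL_r$, where the $a_i$ are letters and $L_i\in\Cs[n]$. The level $\Cs[n+1]$ is its Boolean closure. All levels are closed under quotients~\cite{pzgeneric}.

The Straubing-Th\'erien hierarchy has basis $\ST=\{\emptyset,A^*\}$, and the dot-depth hierarchy has basis $\DD=\{\emptyset,\{\varepsilon\},A^+,A^*\}$. Clearly,
\[
\ST[n]\subseteq\DD[n]\subseteq\ST[n+1].
\]
The dot-depth $\dd(L)$ of a star-free language $L$ is the least integer $n$ such that $L\in\DD[n]$.

We use first-order logic with the order and the letter predicates. A formula in negation normal form is $\Sigma_n$ if the quantifiers along each branch form at most $n$ alternating blocks, starting with a possibly empty existential block. The negations of these formulas are $\Pi_n$. For $n\geq1$, the $\Sigma_n$ sentences define exactly the languages of $\ST[n-1/2]$~\cite{pp}.

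We say that $L_0$ is \emph{$\Cs$-separable} from $L_1$ if some $K\in\Cs$ satisfies $L_0\subseteq K$ and $K\cap L_1=\emptyset$. For two classes $\Cs\subseteq\Ds$, we consider two promise problems.
\begin{itemize}
\item \emph{$(\Cs,\Ds)$-separation}: given $L_0$ and $L_1$ which are either $\Cs$-separable or not $\Ds$-separable, decide which case holds.
\item \emph{$(\Cs,\Ds)$-membership}: given $L$ which is either in $\Cs$ or not in $\Ds$, decide which case holds.
\end{itemize}
Our reductions run in elementary time. They send rejecting pairs $(M,h)$ to the first case and accepting pairs to the second.

\subsection{Stratifications}

Write $u\preceq_{m,k}v$ when every $\Sigma_m$ sentence of quantifier rank at most $k$ that holds in $u$ also holds in $v$. For $m=0$, all words are related. Write $u\simeq_{m,k}v$ when $u\preceq_{m,k}v$ and $v\preceq_{m,k}u$. The next lemma gathers standard consequences of the Ehrenfeucht-Fra\"iss\'e game for $\Sigma_m$ (see~\cite{pzhigher}).

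\begin{lemma}\label{lem:ef}
Let $m,k\in\mathbb N$.
\begin{enumerate}
\item The relation $\preceq_{m,k}$ is a preorder, compatible with concatenation and preserved by morphisms. It gets finer as $m$ or $k$ grows. Moreover, $u\preceq_{m+1,k}v$ implies $v\preceq_{m,k}u$.
\item For $m\ge1$, $L_0$ is $\ST[m]$-separable from $L_1$ if and only if there is a rank $r$ for which no $u\in L_0$ and $v\in L_1$ satisfy $u\simeq_{m,r}v$.
\item If $m\ge1$, $a$ is a letter and $u_1au_2\preceq_{m,k+1}v$, then $v=v_1av_2$ with $u_1\preceq_{m,k}v_1$ and $u_2\preceq_{m,k}v_2$.
\item Let $e=2^{k+1}$. If $z\preceq_{m,k}w$, then $w^{2e+1}\preceq_{m+1,k}w^ezw^e$.
\end{enumerate}
\end{lemma}

We call the use of Item~3 \emph{cutting}. Cutting at $n$ letters lowers the rank by at most $n$. Note also that two words related by $\preceq_{2,1}$ contain the same letters. Two cuts give the following.

\begin{fact}\label{fct:cut}
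Let $m\ge2$, $k\geq1$ and $u\preceq_{m,k+2}v$. If $afb$ is a factor of $u$, where $a,b$ are letters, then $v$ has a factor $agb$ such that $f\preceq_{m,k}g$. In particular, $f$ and $g$ contain the same letters.
\end{fact}

\section{The gap for separation}\label{sec:sep}

This section and the next one prove our first theorem.

\begin{theorem}\label{thm:sep}
For every integer $m\ge4$, $(\ST[4],\ST[m])$-separation is \tower-hard.
\end{theorem}

We first define the objects that the reduction manipulates. We then state two propositions about them and explain why they imply the theorem.

\subsection{Gadgets}

\textbf{Templates.} A \emph{template} over an alphabet $V$ is a word over $V\cup\{\hz,\ho\}$ in which $\hz$ or $\ho$ occurs. These occurrences are the \emph{holes}, and each of them carries a \emph{bit}. Take two new letters $[$ and $]$, and an alphabet $F$ disjoint from $V$ and from the brackets. A \emph{filling} of the template is obtained by replacing each hole by a word $[f]$ with $f\in F^*$. Different holes may receive different words. We call $f$ a \emph{$\hz$-filler} or a \emph{$\ho$-filler}, according to the bit of its hole. A filling always comes with its template, although the bits are not written in the filled word.

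We write $t(P,Q)$ for the filling of $t$ whose $\hz$-fillers all equal $P$ and whose $\ho$-fillers all equal $Q$. When fillings are nested, each layer uses its own copy of its alphabet and of the brackets.

\medskip\noindent
\textbf{Gadgets.} A \emph{gadget} is a pair $G=(\alpha,\beta)$ of regular languages of templates. We consider three properties, in which the alphabet $F$ is arbitrary.
\begin{itemize}
\item $G$ has \emph{gain} $c$ if for every $k$, there are $t_\alpha\in\alpha$ and $t_\beta\in\beta$ such that for all $m\in\mathbb N$ and all words $P,Q$,
\[
P\preceq_{m,k}Q\quad\Longrightarrow\quad t_\alpha(P,Q)\preceq_{m+c,k}t_\beta(P,Q).
\]
\item $G$ is \emph{forward} if for every $k$, there is a rank $r$ with the following property. Let $x$ and $y$ be fillings of templates in $\alpha$ and $\beta$ respectively, such that $x\simeq_{4,r}y$. Then, among the fillers of $x$ and $y$, there are a $\hz$-filler $f$ and a $\ho$-filler $g$ such that $f\preceq_{3,k}g$.
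\item $G$ is \emph{backward} if the same holds with the conclusion $g\preceq_{3,k}f$.
\end{itemize}
Gain will serve for accepting instances: the gadget lifts a relation between fillers by $c$ levels. The two other properties will serve for rejecting instances: in order to reach level 4, one must already have level 3 between fillers. For example, the gadget $G_0=(\{\hz\},\{\ho\})$ has gain $0$, and it is forward by Fact~\ref{fct:cut}.

\subsection{Shifting and reversing}

The first operation raises the gain. It adds one layer of the classical strictness argument.

\begin{proposition}\label{prop:shift}
Given a gadget $G$, one can compute in polynomial time a gadget $G^+$ such that:
\begin{enumerate}
\item if $G$ has gain $c$, then $G^+$ has gain $c+1$;
\item if $G$ is backward, then $G^+$ is forward.
\end{enumerate}
\end{proposition}

\begin{proof}
Take new letters $\langle$ and $\rangle$. In both languages of $G$, substitute the language $\langle\ho^+\rangle$ for $\hz$ and the language $\langle\ho^+\hz\ho^+\rangle$ for $\ho$. A filling for $G^+$ is then also a filling for $G$, with brackets $\langle$ and $\rangle$.

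Fix $k$ and let $e=2^{k+1}$. In the templates witnessing the gain of $G$, replace $\hz$ by $\langle\ho^{2e+1}\rangle$ and $\ho$ by $\langle\ho^e\hz\ho^e\rangle$. If $P\preceq_{m,k}Q$, Lemma~\ref{lem:ef} gives $[Q]^{2e+1}\preceq_{m+1,k}[Q]^e[P][Q]^e$. Applying the gain of $G$ to these two fillers proves Item~1.

For Item~2, let $k\geq 1$. If the rank of the equivalence is large enough, we get $g\preceq_{3,k+2}f$ for a $\ho$-filler $g$ and a $\hz$-filler $f$ of $G$. The word $g$ contains a $\hz$-filler $f'$ of $G^+$. By Fact~\ref{fct:cut}, $f'\preceq_{3,k}g'$ for some filler $g'$ of $G^+$ inside $f$. All such fillers are $\ho$-fillers.
\end{proof}

This operation cannot be repeated on its own, since it consumes a backward gadget and returns a forward one. The second operation closes the loop, and it is where the machine enters.

\begin{proposition}\label{prop:rev}
Given a gadget $G$ and a pair $(M,h)$, one can compute in elementary time a gadget $G^R$ such that:
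\begin{enumerate}
\item if $(M,h)$ accepts and $G$ has gain $c$, then $G^R$ has gain $c$;
\item if $(M,h)$ rejects and $G$ is forward, then $G^R$ is backward.
\end{enumerate}
\end{proposition}

Proposition~\ref{prop:rev} is proved in Section~\ref{sec:rev}. Let us first finish the main argument.

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Given $(M,h)$, start from $G_0$ and let $G_{j+1}=(G_j^R)^+$. As $m$ is fixed, the gadget $G_{m+1}=(\alpha,\beta)$ is computable in elementary time. Take two new letters $p,q$ and let
\[
L_0=\{t(p,q)\mid t\in\alpha\}\qquad\text{and}\qquad L_1=\{t(p,q)\mid t\in\beta\}.
\]
If $(M,h)$ accepts, then $G_j$ has gain $j$ for all $j$. Since $p\preceq_{0,k}q$, we get for every $k$ words $u\in L_0$ and $v\in L_1$ with $u\preceq_{m+1,k}v$, hence $u\simeq_{m,k}v$. Thus $L_0$ is not $\ST[m]$-separable from $L_1$.

If $(M,h)$ rejects, then every $G_j$ is forward. Since $p\not\preceq_{3,1}q$, there is a rank $r$ for which no $u\in L_0$ and $v\in L_1$ satisfy $u\simeq_{4,r}v$. Thus $L_0$ is $\ST[4]$-separable from $L_1$.
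\end{proof}

\section{Reversing a gadget}\label{sec:rev}

We fix $G=(\alpha,\beta)$ and $(M,h)$, and prove Proposition~\ref{prop:rev}. We write configurations of $M$ as words over an alphabet $\Gamma$, in the usual way. Initial configurations, accepting configurations and single steps (as words over $\Gamma^2$) are recognized by NFAs of polynomial size. We assume that the initial state is not accepting.

Here is the idea. The templates of $G^R$ contain nested counters, which a small automaton cannot verify. They are organized in blocks of two kinds. In a block of kind $\ho$, the holes hide numbers called keys, and the automaton verifies only the digit whose address equals the current key. A block of kind $\hz$ has no keys. Suppose that a block of kind $\hz$ is below a block of kind $\ho$ for $\preceq_3$. Then a \emph{single} factor of the former is below factors carrying \emph{all} possible keys, so it is correct at all addresses. Its counters are exponentially longer and serve as addresses in the next round. We use $G$ once per round to obtain such a pair of blocks. The argument can only fail when some $\ho$-filler is below some $\hz$-filler, which is what being backward means.

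\subsection{The construction}

All letters introduced below are new. Each \emph{order} $s\le h$ also has its own copy of the alphabet of $G$, with brackets $[_s$ and $]_s$.

\medskip\noindent
\textbf{Rows.} For $1\le s\le h+1$, an \emph{$s$-row} is a nonempty sequence of \emph{$s$-cells}, enclosed between letters $\lhd_s$ and $\rhd_s$. A $1$-row has exactly one cell. An $s$-cell consists of an $(s-1)$-row, called its \emph{address} and omitted when $s=1$, followed by its \emph{data}.
\begin{itemize}
\item For $s\le h$, the data is a letter $(s,d,d',d'')$ with $d,d',d''\in\{0,1\}$, followed by two pairs of holes. Each pair is $\hz\hz$, $\hz\ho$ or $\ho\hz$. The \emph{input} of the cell is $d$ together with the first pair. Its \emph{output} is $d'$ together with the second pair.
\item For $s=h+1$, the data is a letter $(d,d')\in\Gamma^2$. The input is $d$ and the output is $d'$.
\end{itemize}
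Let $s\le h$. Reading the digits $d$, $d'$ and $d''$ of its cells in binary, an $s$-row carries three numbers: $\vin$, $\vout$ and its \emph{priority}. We require that either all pairs in the data of its cells are $\hz\hz$, or none is. In the first case the row is \emph{blank}. In the second case, we read $\hz\ho$ as the digit $0$ and $\ho\hz$ as the digit $1$. The first and second pairs then give two more numbers, $\kin$ and $\kout$. For an $(h+1)$-row, $\vin$ and $\vout$ are words over $\Gamma$. Every row of order at least $2$ must satisfy the following rule.
\begin{enumerate}
\item[(R1)] The address of its first cell has $\vin=0$. The address of each cell has $\vout=\vin+1$ modulo $2^n$, where $n$ is the number of cells of that address, and has $\kin=\kout$ unless it is blank. The address of the last cell is the only one with $\vout=0$.
\end{enumerate}

\noindent
\textbf{Cores and blocks.} These are defined by downward induction on the order. An \emph{$(h+1)$-core} is a nonempty sequence of $(h+1)$-rows, enclosed between letters $\langle_{h+1}$ and $\rangle_{h+1}$, and subject to the following rule.
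\begin{enumerate}
\item[(R2)] In each row, $(\vin,\vout)$ is a step of $M$. The word $\vin$ of the first row is initial, and the word $\vout$ of the last row is accepting.
\end{enumerate}
Such a core has both \emph{types} $\alpha$ and $\beta$. Now let $s\le h$.
\begin{itemize}
\item An \emph{$s$-marker} is a letter $\#_s$, followed by a hole called its \emph{flag}, followed by an $s$-row of nonzero priority.
\item An \emph{$s$-block} is an alternating sequence of $(s+1)$-cores and $s$-markers, which starts and ends with a core. It must be of kind $\hz$ or of kind $\ho$, as defined below.
\item An \emph{$s$-core of type $\theta\in\{\alpha,\beta\}$} is obtained from a template in $\theta$, written in the copy of order $s$. Each hole with bit $b$ is replaced by $[_sB]_s$, where $B$ is an $s$-block of kind $b$ whose $(s+1)$-cores have type $\theta$. The result is enclosed between letters $\langle_s$ and $\rangle_s$.
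\end{itemize}
Observe that every $(s+1)$-core contains $s$-rows, and that all of them are addresses.

Two consecutive $s$-rows are \emph{linked} if they belong to the same $s$-block or, for $s=h+1$, to the same $(h+1)$-core. Whether two $s$-rows are linked only depends on the set of letters occurring between them. They \emph{match} if they have equally many cells and the output of each cell of the first equals the input of the corresponding cell of the second. A word is \emph{$s$-consistent} if any two linked rows of order at most $s$ in it match.

An $s$-block has \emph{kind $\hz$} if all its $s$-rows are blank and all its $s$-markers have flag $\ho$. It has \emph{kind $\ho$} if none of its $s$-rows is blank and the next three rules hold.
\begin{enumerate}
\item[(R3)] In its first $s$-row, all digits of $\kin$ are $1$. Its last $s$-row has $\kout=0$.
\item[(R4)] Each $s$-marker, say of priority $i$, has one of the following forms:
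\[
\begin{array}{llll}
\text{\emph{keep}:} & \text{flag }\ho, & \kin\ge i, & \kout=\kin;\\
\text{\emph{reset}:} & \text{flag }\ho, & \kin=0, & \kout=i-1;\\
\text{\emph{switch}:} & \text{flag }\hz, & \kin=i, & \kout=i-1.
\end{array}
\]
\item[(R5)] Call an $(s+1)$-cell \emph{selected} if its address has $\vin=\kin$. For any two linked $(s+1)$-rows of the block, the output of each selected cell of the first equals the input of each selected cell of the second.
\end{enumerate}

\noindent
\textbf{The gadget.} The two languages of $G^R$ consist of the $1$-consistent $1$-cores of type $\alpha$ and of type $\beta$, respectively.

We do \emph{not} require consistency at orders above $1$. Every arithmetic condition above compares numbers carried by a single row, so it is checked digit by digit with a constant number of states. For (R5), it suffices to store the sets of outputs of the selected cells in two consecutive rows. At each order, one copy of an NFA of $G$ reads the letters of that order and the kinds of the blocks. Each language of $G^R$ is therefore an intersection of $O(h)$ languages with NFAs of at most exponential size. Hence $G^R$ is computable in elementary time.

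\begin{fact}\label{fct:count}
In an $s$-consistent word, every row of order $n\le s+1$ has $N_{n-1}$ cells. If $n\geq2$, their addresses have the successive values $\vin=0,1,\dots,N_{n-1}-1$.
\end{fact}

\begin{proof}
This is clear for $n=1$. For $n\ge2$, the addresses have $N_{n-2}$ cells by induction. The addresses of two consecutive cells are linked, so they match. By (R1), they count from $0$ to $2^{N_{n-2}}-1$.
\end{proof}

Consider an $s$-consistent $s$-block of kind $\ho$. By (R1), all $s$-rows in one of its $(s+1)$-cores have the same value $\kin=\kout$, which is less than $N_s$. We call it the \emph{key} of this core. The values $\kin$ and $\kout$ of an $s$-marker are the keys of the cores on its left and on its right. By (R3), the first key is $N_s-1$ and the last one is $0$.

\subsection{The accepting case}

Assume that $(M,h)$ accepts and that $G$ has gain $c$. Fix $k$, let $e=2^{k+1}$, and let $t_\alpha,t_\beta$ witness the gain of $G$ for $k$.

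Let $\kappa=(\kappa_1,\dots,\kappa_{s-1})$, where each $\kappa_n$ is a number less than $N_n$ or the symbol $\bot$. An $s$-row is \emph{built on $\kappa$} if it has $N_{s-1}$ cells and, for all $n<s$, every address of order $n$ inside it is as follows. It has $N_{n-1}$ cells and priority $0$, its values $\vin$ and $\vout$ are those of a correct count from $0$, and it has $\kin=\kout=\kappa_n$ (it is blank if $\kappa_n=\bot$). Such a row is determined by $\kappa$ and by the data of its own cells.

We define $s$-cores $C_s^\theta(\kappa)$ by downward induction on $s$. The core $C_{h+1}^\theta(\kappa)$ lists the steps of a fixed accepting computation on $N_h$ cells, in rows built on $\kappa$. It does not depend on $\theta$.

Let $s\le h$. Denote by $\mu_i(\xi,\xi')$ the $s$-marker with flag $\ho$ whose row is built on $\kappa$ and has priority $i$, $\vin=\vout=0$, $\kin=\xi$ and $\kout=\xi'$. The row is blank if $\xi=\xi'=\bot$. Let $\bar\mu_i(\xi,\xi')$ be the same marker with flag $\hz$. Put $D_0(\xi)=C^\theta_{s+1}(\kappa,\xi)$ and $E_0=D_0(0)$. For $1\le i<N_s$, let
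\begin{align*}
D_i(\xi)&=\bigl(D_{i-1}(\xi)\,\mu_i(\xi,\xi)\bigr)^{2e+1}\;D_{i-1}(\xi),\\
E_i&=\bigl(D_{i-1}(i)\,\mu_i(i,i)\bigr)^{e}\;D_{i-1}(i)\,\bar\mu_i(i,i-1)\;\bigl(E_{i-1}\,\mu_i(0,i-1)\bigr)^{e}\;E_{i-1}.
\end{align*}
Finally, let
\[
B^\theta_{\hz}=D_{N_s-1}(\bot),\qquad B^\theta_{\ho}=E_{N_s-1},\qquad C_s^\theta(\kappa)=\langle_s\;t_\theta(B^\theta_{\hz},B^\theta_{\ho})\;\rangle_s .
\]

Let us check the rules. The word $E_i$ starts with a core of key $i$ and ends with a core of key $0$. This gives (R3), and shows that the values $\kin$ and $\kout$ of each marker agree with the neighboring cores. The markers displayed in $E_i$ are keeps, then one switch, then resets. Those inside $D_{i-1}(i)$ are keeps. This gives (R4). The values $\vin$ and $\vout$ of linked rows of order at most $h$ agree, since each run of addresses starts and ends with $0$, and marker rows have $\vin=\vout=0$. Linked $(h+1)$-rows match because they describe a computation. Hence these words are $(h+1)$-consistent. Two linked $(s+1)$-rows lie in the same $(s+1)$-core, so their selected cells have the same address, and (R5) follows. Thus $C_1^\alpha$ and $C_1^\beta$, with $\kappa$ empty, belong to the two languages of $G^R$.

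We now show that they witness gain $c$. Let $P\preceq_{m,k}Q$. For templates $t$ and $t'$, write $t\le_n t'$ when $t(P,Q)\preceq_{n,k}t'(P,Q)$. Changing bits $\hz$ into $\ho$ goes up for $\le_m$. In particular, so does replacing $\bot$ by numbers in a marker or in $D_i(\bot)$.

We claim that $D_i(\bot)\le_m E_i$ for all $i$. This is clear for $i=0$. For $i\geq1$, let
\[
w=D_{i-1}(\bot)\,\mu_i(\bot,\bot)\qquad\text{and}\qquad z=D_{i-1}(\bot)\,\bar\mu_i(\bot,\bot).
\]
We have $z\le_m w$. Item~4 of Lemma~\ref{lem:ef} then gives
\[
D_i(\bot)=w^{2e+1}D_{i-1}(\bot)\ \le_m\ w^e\,z\,w^e\,D_{i-1}(\bot).
\]
Each factor on the right is below the corresponding factor of $E_i$, by raising bits and by the induction hypothesis $D_{i-1}(\bot)\le_mE_{i-1}$. This proves the claim. In particular, $B^\alpha_{\hz}\le_mB^\alpha_{\ho}$.

It remains to prove that $C_s^\alpha(\kappa)\le_{m+c}C_s^\beta(\kappa)$ for all $\kappa$, by downward induction on $s$. For $s=h+1$ the two cores are equal. For $s\le h$, the blocks $B_b^\alpha$ and $B_b^\beta$ differ only by the type of their $(s+1)$-cores, so induction yields $B_b^\alpha\le_{m+c}B_b^\beta$ for both bits $b$. Using first the gain of $G$, we obtain
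\[
t_\alpha(B^\alpha_{\hz},B^\alpha_{\ho})\ \le_{m+c}\ t_\beta(B^\alpha_{\hz},B^\alpha_{\ho})\ \le_{m+c}\ t_\beta(B^\beta_{\hz},B^\beta_{\ho}).
\]
The case $s=1$ is Item~1 of Proposition~\ref{prop:rev}.

\subsection{The rejecting case}\label{sec:reject}

Assume that $(M,h)$ rejects and that $G$ is forward. Fix $k\ge1$. Let $x$ and $y$ be fillings of templates in the first and second language of $G^R$, such that
\begin{equation}\label{eq:clean}
\text{among the fillers of $x$ and $y$, no $\ho$-filler $g$ and $\hz$-filler $f$ satisfy $g\preceq_{3,k}f$.}
\end{equation}
We must find a rank $r_1$, independent of $x$ and $y$, such that $x\not\simeq_{4,r_1}y$.

From now on, rows, markers, cores and blocks are filled occurrences inside $x$ or $y$. Their bits, and the notions defined from bits, are read in the template. Let $\lambda$ bound the length, as a template, of all rows and markers in which each row of order $n$ has $N_{n-1}$ cells. Let $\rho=\max(k,2\lambda+1)$. The proof rests on two lemmas, which are proved in Appendix~\ref{app:rev}. The first one is the combinatorial heart of the construction.

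\begin{lemma}\label{lem:allkeys}
Let $s\le h$ and $r\ge\rho$. Let $B$ and $B'$ be $s$-consistent $s$-blocks of kinds $\hz$ and $\ho$, such that $B\preceq_{3,\,r+2+6\lambda N_s}B'$. Then $B$ has an $(s+1)$-core $C$ with the following property: for every $\xi<N_s$, $B'$ has an $(s+1)$-core $C_\xi$ of key $\xi$ such that $C\preceq_{3,r}C_\xi$.
\end{lemma}

\begin{lemma}\label{lem:verify}
Let $s\le h$. Let $Z$ be an $s$-consistent $(s+1)$-core and $B'$ be an $s$-consistent $s$-block of kind $\ho$. Assume that for every $\xi<N_s$, $B'$ has an $(s+1)$-core $C_\xi$ of key $\xi$ such that $Z\preceq_{3,\rho+6\lambda}C_\xi$. Then $Z$ is $(s+1)$-consistent.
\end{lemma}

We use them to prove the following statement, by downward induction on $s\leq h+1$.
\begin{quote}
$(\ast_s)$\quad There is a rank $r_s$, independent of $x$ and $y$, such that no $s$-consistent $s$-cores $U$ of $x$ and $W$ of $y$ satisfy $U\simeq_{4,r_s}W$.
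\end{quote}
By Fact~\ref{fct:count} and (R2), an $(h+1)$-consistent $(h+1)$-core describes an accepting computation on $N_h$ cells. There is none, so $(\ast_{h+1})$ holds with $r_{h+1}=0$.

Let $s\le h$. Put $r=\max(r_{s+1},\rho+6\lambda)$. Let $r'\ge r$ be a rank given by the fact that $G$ is forward, for the target rank $r+2+6\lambda N_s$. We take $r_s=r'+2$. Suppose that $U\simeq_{4,r_s}W$ contradicts $(\ast_s)$.

By Fact~\ref{fct:cut}, removing the outer letters $\langle_s$ and $\rangle_s$ from $U$ and $W$ leaves two $\simeq_{4,r'}$-equivalent words. They are fillings of templates in $\alpha$ and $\beta$, whose fillers are the $s$-blocks. As $G$ is forward, we find in $U$ or $W$ two blocks $B$ and $B'$ to which Lemma~\ref{lem:allkeys} applies. Let $C$ and the $C_\xi$ be the resulting cores.

We now recover an equivalence at level 4. By Fact~\ref{fct:cut}, every $(s+1)$-core of $U$ is $\preceq_{4,r}$-below an $(s+1)$-core of $W$, and conversely. Starting from $C$, we thus build an infinite $\preceq_{4,r}$-increasing sequence of cores, taken alternately in $U$ and $W$. Some core occurs twice in it. Hence there are $(s+1)$-cores $Z$ of $U$ and $Z'$ of $W$ such that
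\[
C\preceq_{4,r}Z\simeq_{4,r}Z'.
\]
By Item~1 of Lemma~\ref{lem:ef}, both $Z$ and $Z'$ are $\preceq_{3,r}$-below $C$, hence below every $C_\xi$. They are $s$-consistent, being factors of $U$ and $W$. Lemma~\ref{lem:verify} shows that they are $(s+1)$-consistent, which contradicts $(\ast_{s+1})$.

Since $x$ and $y$ are $1$-consistent $1$-cores, $(\ast_1)$ gives $x\not\simeq_{4,r_1}y$. Therefore $G^R$ is backward, and Proposition~\ref{prop:rev} is proved.

\section{The gap for membership}\label{sec:mem}

We turn to our second theorem. Recall that $\ST[11/2]$ is the class defined by $\Sigma_6$ sentences.

\begin{theorem}\label{thm:mem}
For every integer $m\ge6$, $(\ST[11/2],\ST[m])$-membership is \tower-hard, even when the input is known to be star-free.
\end{theorem}

Theorem~\ref{thm:sep} does not give this directly: two languages may have a separator of low level while both have a high level. We use a generic reduction which preserves the gap.

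\subsection{From separation to membership}

Theorem~\ref{thm:mem} is immediate from Theorem~\ref{thm:sep} and the next proposition.

\begin{proposition}\label{prop:mem}
Fix $m\geq 4$. Given NFAs for $L_0,L_1\subseteq A^*$, one can compute in elementary time an NFA for a star-free language $L$ such that:
\begin{enumerate}
\item if $L_0$ is not $\ST[m]$-separable from $L_1$, then $L\notin\ST[m]$;
\item if $L_0$ is $\ST[4]$-separable from $L_1$, then $L\in\ST[11/2]$.
\end{enumerate}
\end{proposition}

The idea is to annotate words with their runs, and to write each bit of a state as a smaller annotated word. A separator, if there is one, decodes all these bits at once.

\medskip\noindent
\textbf{Construction.} Let $\As_0$ and $\As_1$ be the two NFAs. For a suitable $n$, name their states by distinct vectors in $\{0,1\}^{2n}$, so that the states of $\As_0$ end with $0^n$ and those of $\As_1$ start with $1^n$. For the componentwise order, the vector $1^n0^n$ lies above the former and below the latter.

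We define languages $H_j^0$ and $H_j^1$ by induction on the \emph{stage} $j$. Let $H_0^0=\{p\}$ and $H_0^1=\{q\}$, where $p$ and $q$ are letters. Each stage $j\ge1$ has its own copy of $A$ and its own letters $\#,\$_0,\dots,\$_{2n}$. A \emph{code} of a vector $(b_1,\dots,b_{2n})$ is a word
\[
\$_0\,f_1\,\$_1\cdots f_{2n}\,\$_{2n}\qquad\text{with } f_i\in H_{j-1}^{b_i}\text{ for all }i.
\]
A \emph{record of side $b$} is a word $c_0a_1c_1\cdots a_lc_l$, where $c_0,\dots,c_l$ are codes of the states in an accepting run of $\As_b$ on $a_1\cdots a_l$. The latter word is its \emph{trace}. Consider the words $\#w_1\#\cdots\#w_i\#$, where $i\ge1$ and $w_1,\dots,w_i$ are records. We put such a word in $H_j^0$ if all these records have side $1$, and in $H_j^1$ otherwise.

By induction, $H_j^0\cap H_j^1=\emptyset$, since a code determines its vector and a record determines its side. We let $L$ be the complement of $H^1_{m+1}$. An NFA for it is computable in elementary time.

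\medskip\noindent
\textbf{Proof of Item 1.} Fix $k$, and take $u\in L_0$ and $v\in L_1$ with $u\simeq_{m,k}v$. For $j\le m+1$, we build $P_j\in H_j^0$ and $Q_j\in H_j^1$ with $P_j\preceq_{j,k}Q_j$. We start with $P_0=p$ and $Q_0=q$.

For $j\geq 1$, write all codes with $P_{j-1}$ and $Q_{j-1}$. Let $w_0$ be a record of side $0$ with trace $u$, and $w_1$ be a record of side $1$ with trace $v$. Let $c$ be the code of $1^n0^n$, and let $\sigma$ be the morphism $a\mapsto ac$. Then
\[
w_0\ \preceq_{j-1,k}\ c\,\sigma(u)\ \preceq_{j-1,k}\ c\,\sigma(v)\ \preceq_{j-1,k}\ w_1 .
\]
With $e=2^{k+1}$, Lemma~\ref{lem:ef} allows us to take $P_j=\#(w_1\#)^{2e+1}$ and $Q_j=\#(w_1\#)^e\,w_0\#\,(w_1\#)^e$. In the end, $P_{m+1}\simeq_{m,k}Q_{m+1}$, while $P_{m+1}\in L$ and $Q_{m+1}\notin L$. As $k$ is arbitrary, $L\notin\ST[m]$.

\medskip\noindent
\textbf{Proof of Item 2.} Let $W_0=\{p,q\}$. Define $W_j$ like $H_j^0\cup H_j^1$, but with arbitrary words $f_i\in W_{j-1}$ in the codes and no condition on runs. We keep the terms code, record and trace for these words. Membership in $W_j$ is determined by the prefixes, suffixes and factors of length at most three of the projections onto the letters of stages $\ge i$, for $i\le j$. Hence $W_j\in\ST[2]$.

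Let $K\in\ST[4]$ contain $L_0$ and avoid $L_1$. We assign a \emph{guess} $g(f)\in\{0,1\}$ to every $f\in W_j$. Let $g(p)=0$ and $g(q)=1$. For $j\ge1$, let $g(f)=1$ if and only if some record of stage $j$ in $f$ has its trace in $K$. The guess ignores the letters of lower stages, and ``$g(f)=1$'' is a $\Sigma_5$ property of the endpoints of $f$. Through the guesses of its factors $f_i$, each code yields a vector. Call a record \emph{sound} if the vectors of its codes form an accepting run of $\As_0$ or $\As_1$ on its trace.

We claim that $f\in W_j$ belongs to $H_j^b$ if and only if $g(f)=b$ and all records in $f$, at all stages, are sound. This is clear for $j=0$. Let $j\geq1$ and $f\in H_j^b$. By induction, the records of lower stages are sound and the guesses of stage $j-1$ are the true bits. Hence the records of stage $j$ are sound as well. Their traces are in $K$ exactly when they have side $0$, so $g(f)=b$. Conversely, if all records in $f$ are sound, then by induction each factor $f_i$ belongs to $H_{j-1}^{g(f_i)}$. Hence $f\in H_j^0\cup H_j^1$, and the first direction shows that $f\in H_j^{g(f)}$.

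A record is unsound exactly when its first vector is not an initial state, or its last vector is not a final state, or two consecutive vectors and the letter between them do not form a transition. To express this, quantify existentially over the delimiters of one or two codes and their neighbors of the same stage, and test a Boolean combination of $\Pi_1$ conditions and guesses. This is a $\Sigma_6$ sentence. By the claim, $f\in L$ if and only if $f\notin W_{m+1}$, or $g(f)=0$, or some record in $f$ is unsound. Hence $L$ is defined by a $\Sigma_6$ sentence.

Finally, $L$ is star-free in all cases. Indeed, the same local tests, with guesses replaced by first-order definitions of $H_{j-1}^0$ and $H_{j-1}^1$, give first-order definitions of $H_j^0$ and $H_j^1$. This proves Proposition~\ref{prop:mem}.

\subsection{Applications}

We begin with the approximation of dot-depth.

\begin{corollary}\label{cor:approx}
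Let $\varphi:\mathbb N\to\mathbb N$ be any function. No algorithm running in elementary time computes, from a star-free language $L$, an integer $n$ such that $\dd(L)\le n\le\varphi(\dd(L))$.
\end{corollary}

\begin{proof}
Take $m\ge6$ larger than $\varphi(0),\dots,\varphi(6)$. If $L\in\ST[11/2]$, then $\dd(L)\le6$ and $n<m$. If $L\notin\ST[m]$, then $n\ge\dd(L)\ge m$. The algorithm would thus contradict Theorem~\ref{thm:mem}.
\end{proof}

An exact algorithm for an intermediate class also solves the gap problem. This gives the next statement, in which the classes are arbitrary.

\begin{corollary}\label{cor:between}
If $\ST[4]\subseteq\Cs\subseteq\ST[m]$ for some $m$, then $\Cs$-separation is \tower-hard. If $\Cs$ contains $\ST[11/2]$ and the star-free languages in $\Cs$ have bounded dot-depth, then $\Cs$-membership is \tower-hard.
\end{corollary}

\begin{remark}
An \emph{$\omega$-identity} is an equation between terms built with products and idempotent powers. Finitely many of them can be checked on a syntactic monoid in polynomial time. By Corollary~\ref{cor:between}, any finite set of $\omega$-identities that holds at level 6 also holds for star-free languages of arbitrarily large dot-depth.
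\end{remark}

Every star-free language has a first-order definition whose length is elementary in the size of an NFA for it (see~\cite{wilke}). This is lost under any bound on alternation, even a very generous one.

\begin{corollary}
Let $m\ge6$ and let $\psi$ be an elementary function. There is a language in $\ST[11/2]$, recognized by an NFA of some size $n$, that is not defined by any Boolean combination of prenex $\Sigma_m$ sentences of total length at most $\psi(n)$.
\end{corollary}

\begin{proof}
Otherwise, one solves $(\ST[11/2],\ST[m])$-membership as follows. Enumerate all these Boolean combinations, translate each of them into an automaton, and compare it with the input. The translation needs one determinization per quantifier block, so it is elementary when $m$ is fixed.
\end{proof}

Finally, the gaps depend neither on the basis nor on large alphabets. A \emph{group language} is a language recognized by a finite group. The following result is proved in Appendix~\ref{app:bases}. It contrasts with the polynomial time algorithms of~\cite{pzcomp} for levels 1/2 and 1.

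\begin{corollary}\label{cor:bases}
Let $\Cs$ be a basis that is finite or consists of group languages, and let $m\ge7$. Over a fixed two-letter alphabet, both $(\Cs[5],\Cs[m])$-separation and $(\Cs[13/2],\Cs[m])$-membership are \tower-hard.
\end{corollary}

\section{Conclusion}

We proved that separation at level 4 and membership at level 11/2 remain non-elementary when the answer may be wrong by any fixed number of levels. The difficulty of the dot-depth problem therefore does not lie in telling consecutive levels apart. It is already present in the task of certifying any given bound.

Several questions remain. We do not know whether 4 and 11/2 are the lowest levels at which such gaps start. Our reductions also grow quickly with $m$, so the gap is small compared with the size of the automata. It would be interesting to know whether an elementary algorithm can approximate dot-depth within a factor that depends on this size, such as its logarithm. Finally, the same question can be asked for the least depth of polynomial size circuits recognizing a star-free language.

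\appendix

\section{Appendix to Section~\ref{sec:rev}}\label{app:rev}

We prove Lemmas~\ref{lem:allkeys} and~\ref{lem:verify}. We keep the notation of Section~\ref{sec:reject} and Assumption~\eqref{eq:clean}. Here, a \emph{factor} is a filled factor of the template of $x$ or $y$, and its \emph{size} is its length as a template. By Fact~\ref{fct:count}, all $s$-markers and $(s+1)$-rows of an $s$-consistent factor have size at most $\lambda$. Both proofs use the following fact.

\begin{fact}\label{fct:match}
Let $r\ge\rho$ and let $u,v$ be factors.
\begin{enumerate}
\item Assume that $u\preceq_{3,r+6\lambda}v$ and $u=u_0p_1u_1\cdots p_nu_n$, where $n\le3$ and the $p_j$ are factors of size at most $\lambda$. Then $v=v_0q_1v_1\cdots q_nv_n$, where $u_j\preceq_{3,r}v_j$ for all $j$, and the template of each $q_j$ is obtained from that of $p_j$ by changing some bits $\hz$ into $\ho$.
\item If $u\preceq_{3,r}v$ and both are $s$-consistent, then the same priorities occur among the $s$-markers of $u$ and of $v$.
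\end{enumerate}
\end{fact}

\begin{proof}
For Item~1, cut $u$ at every letter of the $p_j$ that is not inside a filler. There are at most $6\lambda$ such letters. Corresponding parts of $u$ and $v$ contain the same letters. Hence empty parts correspond to empty parts, and each filler $f$ of $p_j$ corresponds to a filler $f'$ with $f\preceq_{3,r}f'$. Thus $p_j$ and $q_j$ have the same template up to bits. Since $r\geq k$, Assumption~\eqref{eq:clean} shows that $f'$ is a $\ho$-filler whenever $f$ is.

For Item~2, we have $u\simeq_{2,r}v$ and $r>2\lambda$. Cutting in the same way shows that each $s$-marker of either word occurs in the other one, up to bits and fillers. Its priority depends on neither.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:allkeys}}

In this proof, ``core'' means $(s+1)$-core and ``marker'' means $s$-marker. A \emph{segment} of a block is a factor that starts and ends with a core. A segment of $B'$ is \emph{$i$-constant} if all its cores have key $i$. It is \emph{$i$-descending} if its first core has key $i$, its last core has key $0$, and its markers have priority at most $i$. The whole block $B'$ is $(N_s-1)$-descending.

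Let $\ell_i=r+2+6\lambda i$. It suffices to prove the following statement by induction on $i<N_s$.
\begin{quote}
If $S$ is a segment of $B$, $S'$ is an $i$-descending segment of $B'$ and $S\preceq_{3,\ell_i}S'$, then $S$ has a core that is $\preceq_{3,r}$-below a core of key $\xi$ in $S'$, for each $\xi\le i$.
\end{quote}
We first note a consequence of Fact~\ref{fct:cut}. If two segments satisfy $T\preceq_{3,r+2}T'$, then every core of $T$ is $\preceq_{3,r}$-below a core of $T'$. This settles the case $i=0$: as priorities are nonzero, $S'$ is then a single core of key $0$.

Let $i\ge1$. The markers of priority $i$ split $S$ and $S'$ into segments, which we call \emph{pieces}. Let us describe those of $S'$, using (R4). Until the first switch, the key remains equal to $i$, since a reset needs the key $0$. The last key is $0$, so there is a switch, and the first one has priority $i$. After it, all keys are less than $i$, so all further markers of priority $i$ are resets. Consequently, $S'$ has exactly one switch of priority $i$. The pieces before it are $i$-constant, and the pieces after it are $(i-1)$-descending.

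Let $S_1,\dots,S_n$ be the pieces of $S$. Call $S_j$ \emph{early} if it is $\preceq_{3,\ell_{i-1}}$-below a piece of $S'$ located before this switch. Call it \emph{late} if it is $\preceq_{3,\ell_{i-1}}$-below a piece located after it. We show that some piece is both early and late.

By Item~2 of Fact~\ref{fct:match}, we have $n\ge2$. Apply Item~1 to at most three consecutive markers of priority $i$ in $S$. They correspond to markers of priority $i$ in $S'$. A piece of $S$ that is delimited by these markers or by the ends of $S$ corresponds to a factor without markers of priority $i$, by Item~2. This factor is therefore a piece of $S'$. We use this in three ways.
\begin{itemize}
\item With the first marker, $S_1$ corresponds to the first piece of $S'$. So $S_1$ is early.
\item With the last marker, $S_n$ corresponds to the last piece of $S'$. So $S_n$ is late.
\item With the markers that delimit $S_j$ and $S_{j+1}$, these two pieces correspond to two consecutive pieces of $S'$. The marker between $S_j$ and $S_{j+1}$ has flag $\ho$, because $B$ has kind $\hz$. Hence the corresponding marker has flag $\ho$ as well, and it is not the switch. So $S_j$ and $S_{j+1}$ are both early or both late.
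\end{itemize}
Let $j$ be the largest index such that $S_j$ is early. If $j=n$, then $S_j$ is late by the second point. Otherwise $S_{j+1}$ is not early, and $S_j$ is late by the third point.

Since $S_j$ is late, the induction hypothesis gives a core $C$ of $S_j$ that is $\preceq_{3,r}$-below cores of keys $0,\dots,i-1$. Since $S_j$ is early, it is below an $i$-constant piece, so $C$ is also $\preceq_{3,r}$-below a core of key $i$. This completes the induction. \qed

\subsection{Proof of Lemma~\ref{lem:verify}}

Let $R$ and $R'$ be linked $(s+1)$-rows of $Z$. By Fact~\ref{fct:count}, both have $N_s$ cells, with addresses $0,\dots,N_s-1$. Fix $\xi<N_s$. We show that the output of the cell with address $\xi$ in $R$ equals the input of the cell with address $\xi$ in $R'$.

Apply Item~1 of Fact~\ref{fct:match} to $Z\preceq_{3,\rho+6\lambda}C_\xi$, with the factors $R$ and $R'$. We obtain $(s+1)$-rows $\hat R$ and $\hat R'$ of $C_\xi$, whose templates differ from those of $R$ and $R'$ only by bits raised from $\hz$ to $\ho$. The same letters occur between $\hat R$ and $\hat R'$ as between $R$ and $R'$, so $\hat R$ and $\hat R'$ are linked. All $s$-rows of $C_\xi$ have $\kin=\xi$. Hence the cells with address $\xi$ are selected, and (R5) for the block $B'$ gives the desired equality for $\hat R$ and $\hat R'$.

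It remains to transfer this equality to $R$ and $R'$. The letters of the data are unchanged, which suffices when $s=h$. When $s<h$, we must also compare pairs of holes. The rows $R$ and $R'$ lie in the same $(s+1)$-block, so either both are blank or neither is. If both are blank, the two pairs are $\hz\hz$. Otherwise, each of them is $\hz\ho$ or $\ho\hz$. Raising a bit would produce $\ho\ho$, which is not allowed in a row. Hence these pairs are unchanged in $\hat R$ and $\hat R'$, and they are equal. \qed

\section{Appendix to Section~\ref{sec:mem}}\label{app:bases}

We prove Corollary~\ref{cor:bases}. Consider an instance over $A=\{a_1,\dots,a_n\}$ of the problem of Theorem~\ref{thm:sep} or Theorem~\ref{thm:mem}, with upper level $m+1$. We encode each letter $a_i$ by a language $X_i\subseteq\{c,d\}^+$, whose words are identified by a factor $w_i$.
\begin{itemize}
\item Assume that $\Cs$ is finite. Fix a morphism $\eta$ into a finite monoid that recognizes all languages of $\Cs$ over $\{c,d\}$, and fix $l\ge2$ such that all $l$-th powers are idempotent in this monoid. Let
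\[
X_i=\{dc^{l(i+1)}(dc^l)^{l-1}\}\qquad\text{and}\qquad w_i=dc^{l(i+1)}d.
\]
\item Assume that $\Cs$ consists of group languages. Let
\[
w_i=cc(dc)^ic\qquad\text{and}\qquad X_i=w_i\,\{cc,ccc,dd,ddd\}^*.
\]
\end{itemize}
For $K\subseteq A^*$, let $X(K)$ be obtained by substituting $X_i$ for each $a_i$. The reduction applies $X$ to the input languages. In a word of $X(A^*)$, the successive occurrences of the factors $w_i$ spell the encoded word. Moreover, $X(A^*)$ is defined by conditions on prefixes, suffixes and factors of bounded length, so it belongs to $\ST[2]$.

The property ``an occurrence of $w_i$ starts at this position'' is both $\Sigma_2$ and $\Pi_2$. Substituting it for the letter predicates and relativizing the quantifiers adds one quantifier block. Hence $K\in\ST[4]$ implies $X(K)\in\ST[5]\subseteq\Cs[5]$, and $K\in\ST[11/2]$ implies $X(K)\in\ST[13/2]\subseteq\Cs[13/2]$. This handles the first case of both promises.

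For the second case, let $K'\in\Cs[m]$. It is built from finitely many languages of $\Cs$, all recognized by a single morphism $\eta$. We take the morphism fixed above if $\Cs$ is finite, and a morphism onto a finite group otherwise. There are words $x_i\in X_i$ that are all mapped by $\eta$ to the same idempotent. In the finite case, this idempotent is $\eta(dc^l)^l$. In the group case, the images of $cc,ccc,dd,ddd$ generate the group, so we can choose $x_i$ with $\eta(x_i)=1$.

Let $\sigma$ be the morphism $a_i\mapsto x_i$. The inverse image under $\sigma$ of a language recognized by $\eta$ is one of $\emptyset$, $\{\varepsilon\}$, $A^+$ and $A^*$. Inverse images commute with Boolean operations, and for every letter $b$,
\[
\sigma^{-1}(K_1bK_2)=\bigcup_{i\le n}\ \bigcup_{x_i=ubv}\sigma^{-1}(K_1u^{-1})\;a_i\;\sigma^{-1}(v^{-1}K_2).
\]
The levels built on the languages recognized by $\eta$ are closed under quotients. An induction on the level thus gives $\sigma^{-1}(K')\in\DD[m]\subseteq\ST[m+1]$. If $K'$ separates $X(L_0)$ from $X(L_1)$, then $\sigma^{-1}(K')$ separates $L_0$ from $L_1$. If $K'=X(L)$, then $\sigma^{-1}(K')=L$. Hence the second case of both promises is preserved as well. \qed

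\end{document}
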